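\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\def\bbR{\mathbb{R}}
\def\bbE{\mathbb{E}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\bR{\mathbf{R}}
\def\HS{\mathrm{HS}}
\def\op{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Weighted Estimates for Triangular Fourier Multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend H\"ormander's theorem to the triangular singular integrals
$\int_{\bbR^n} f_1(x-t,y)f_2(x,y-t)K(t)\,dt$. In every dimension, boundedness of $\widehat K$ and H\"ormander's integral condition imply all H\"older type bounds with $1<p_1,p_2,p<\infty$. Under a Sobolev condition of order $s>n/2$ we determine the range of sparse bounds up to its boundary. Estimates with multiple weights follow, both for the operator and for its commutators with vector $BMO$ functions.
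\end{abstract}

\maketitle

\section{Introduction and Main Results}

The bilinear multipliers of Coifman and Meyer \cite{CM} are singular at one point, and the bilinear Hilbert transform of Lacey and Thiele \cite{LT} is singular along a line. Demeter and Thiele \cite{DT} met a still more singular operator, the triangular Hilbert transform. Its bounds contain both Carleson's theorem and uniform bounds for the bilinear Hilbert transforms \cite{KTZ}.

Our subject is the whole family of multipliers with this singularity. Let $m\in L^\infty(\bbR^n)$ and $K=\check m$. For $f_1,f_2\in C_c^\infty(\bbR^{2n})$ put
\begin{align*}
T_m(f_1,f_2)(x,y)&=\int_{\bbR^{4n}}e^{2\pi i(x,y)\cdot(\xi+\eta)}m(\xi'+\eta'')\widehat{f_1}(\xi)\widehat{f_2}(\eta)\,d\xi\,d\eta\\
&=\int_{\bbR^n}f_1(x-t,y)f_2(x,y-t)K(t)\,dt,
\end{align*}
where $\xi=(\xi',\xi'')$ and $\eta=(\eta',\eta'')$. We use the two conditions of H\"ormander \cite{H}. The first is that $K$ is locally integrable away from $0$ and
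\begin{equation}\label{eq:hor}
[K]:=\|m\|_\infty+\sup_{y\ne0}\int_{|t|>2|y|}|K(t-y)-K(t)|\,dt<\infty.
\end{equation}
The second is
\begin{equation}\label{eq:sob}
[m]_s:=\|m\|_\infty+\sup_{R>0}\|m(R\,\cdot)\psi\|_{H^s(\bbR^n)}<\infty,
\end{equation}
where $0\le\psi\in C_c^\infty(\bbR^n\setminus\{0\})$ and $\sum_k\psi(2^{-k}\xi)=1$ for $\xi\ne0$. For $s>n/2$ the second condition implies the first.

In \cite{To}, Tomita proved a H\"ormander theorem for multilinear multipliers with a point singularity. In \cite{LS}, Li and Sun estimated such multipliers and their commutators with the multiple weights of \cite{LOPTG}, in a class that shrinks as $s$ decreases.

For multipliers singular along a line, Culiuc, Di Plinio and Ou \cite{CDO} obtained sparse and weighted bounds. Chen, Hsu and Lin \cite{CHL} found the sharp Sobolev exponent, and Becker and Durcik \cite{BD} estimated shifted bilinear Hilbert transforms.

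In \cite{OA}, the triangular Hilbert transform, which is the case $n=1$, $K(t)=1/t$, was shown to map $L^3\times L^3$ into $L^{3/2}$. In \cite{LLWW}, Li, Liu, Wang and Wu reached all exponents $1<p_1,p_2,p<\infty$, through a testing inequality with local $L^q$ averages, $q>2$. They also treated odd homogeneous kernels by rotations. General Calder\'on--Zygmund kernels, which occur in a conjecture of Becker, Durcik and Lin \cite[Conjecture 1]{BDL}, are not covered there. We show that the hypothesis of the linear theory is enough.

\begin{Theorem}\label{thm:hor}
Let $1<p_1,p_2,p<\infty$ with $1/p_1+1/p_2=1/p$. If $(\ref{eq:hor})$ holds, then
\[
\|T_m(f_1,f_2)\|_{L^p(\bbR^{2n})}\le C[K]\,\|f_1\|_{p_1}\|f_2\|_{p_2}.
\]
\end{Theorem}

\begin{Corollary}\label{cor:maps}
Suppose in addition that $K$ is integrable, and let $A,B$ be real $d\times n$ matrices. Then
\[
\Big\|\int_{\bbR^n}f_1(\cdot-At)f_2(\cdot-Bt)K(t)\,dt\Big\|_{L^p(\bbR^d)}\le C[K]\,\|f_1\|_{p_1}\|f_2\|_{p_2},
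\]
with $C$ independent of $A$, $B$, $d$ and $\|K\|_1$.
\end{Corollary}

Write $\langle f\rangle_{r,Q}=(|Q|^{-1}\int_Q|f|^r)^{1/r}$. A family $\mathcal S$ of cubes in $\bbR^{2n}$ is called sparse if there are disjoint sets $E_Q\subset Q$ with $|E_Q|\ge\frac12 15^{-2n}|Q|$. The following weights come from \cite{CDO,LMO}.

\begin{Definition}\label{def:w}
Let $\vec P=(p_1,p_2)$ and $p$ be as in Theorem~\ref{thm:hor}, and put $p_0=p'$. For $\vec w=(w_1,w_2)$ put $v_{\vec w}=w_1^{p/p_1}w_2^{p/p_2}$ and $w_0=v_{\vec w}^{1-p'}$. Let $\vec r=(r_0,r_1,r_2)$ with $1\le r_j<p_j$. Then $\vec w\in A_{\vec P,\vec r}$ means that
\begin{equation}\label{eq:w}
\sup_Q\prod_{j=0}^2\bigg(\frac1{|Q|}\int_Qw_j^{-r_j/(p_j-r_j)}\bigg)^{1/r_j-1/p_j}<\infty.
\end{equation}
\end{Definition}

The class $A_{\vec P/r}$ of \cite{LS} is the case $\vec r=(1,r,r)$.

\begin{Theorem}\label{thm:main}
Suppose that $n/2<s\le n$, that $(\ref{eq:sob})$ holds, and that $1<r_0,r_1,r_2<\infty$ satisfy
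\begin{equation}\label{eq:range}
\frac1{r_i}+\frac1{r_j}<1\quad(i\ne j),\qquad \frac1{r_0}+\frac1{r_1}+\frac1{r_2}<1+\frac{s}{2n}.
\end{equation}
Then, for bounded functions with compact support,
\begin{equation}\label{eq:sparse}
\Big|\int T_m(f_1,f_2)f_0\Big|\le C[m]_s\sup_{\mathcal S\ \mathrm{sparse}}\ \sum_{Q\in\mathcal S}|Q|\prod_{j=0}^2\langle f_j\rangle_{r_j,Q}.
\end{equation}
If also $r_j<p_j$ for $j=0,1,2$ and $\vec w\in A_{\vec P,\vec r}$, then
\begin{equation}\label{eq:weighted}
\|T_m(f_1,f_2)\|_{L^p(v_{\vec w})}\le C[m]_s\|f_1\|_{L^{p_1}(w_1)}\|f_2\|_{L^{p_2}(w_2)}.
\end{equation}
\end{Theorem}

Both the smoothness and the exponents are sharp up to endpoints.

\begin{Proposition}\label{prop:sharp}
If $(\ref{eq:sparse})$ holds for all $m$, then $(\ref{eq:range})$ holds with $\le$ in place of $<$. If $0<s<n/2$, then the norm of $T_m:L^{p_1}\times L^{p_2}\to L^p$ is not bounded by $C[m]_s$ for any exponents as in Theorem~\ref{thm:hor}.
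\end{Proposition}

For $\vec b=(b_1,b_2)\in BMO(\bbR^{2n})^2$, the commutator is
\[
T_{m;\vec b}(f_1,f_2)=(b_1+b_2)T_m(f_1,f_2)-T_m(b_1f_1,f_2)-T_m(f_1,b_2f_2).
\]

\begin{Theorem}\label{thm:comm}
Under the hypotheses of $(\ref{eq:weighted})$,
\[
\|T_{m;\vec b}(f_1,f_2)\|_{L^p(v_{\vec w})}\le C[m]_s\max_i\|b_i\|_{BMO}\,\|f_1\|_{L^{p_1}(w_1)}\|f_2\|_{L^{p_2}(w_2)}.
\]
\end{Theorem}

The telescoping of energies for entangled forms goes back to Kova\v c \cite{Ko}. From \cite{OA} we take the use of trace energies, the trace inequality of Lemma~\ref{lem:trace} and the comparison of Hessians. From \cite{LLWW} we take a logarithmic energy, the isolation of two mixed products, their recovery from several resolvents, and the splitting by row and column densities. We prove all that we use of these ideas.

The new difficulty is that a rough kernel contains bumps whose distance from the origin is arbitrarily large compared with their width. Lemmas~\ref{lem:log} and~\ref{lem:mixed} show that the energies can be followed along such distant points with no loss at all. Lemma~\ref{lem:dual} shows that the resulting estimate pairs with $(\ref{eq:hor})$.

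Our results stop at the triangle. We have not been able to extend them to the simplex Hilbert transform with four or more functions. Nor do we treat maximal truncations or the boundary of $(\ref{eq:range})$.

From now on $|x|$ is the maximum norm. The constants implied by $\lesssim$ may depend on $n$, the exponents and a small parameter $\epsilon>0$.

\section{Proof of the Main Results}

We first make the form symmetric. Put
\[
F(x,y)=f_0(x,y),\quad G(y,z)=f_1(-y-z,y),\quad H(z,x)=f_2(x,-x-z).
\]
These substitutions preserve measure. Give $\Pi_t=\{(x,y,z):x+y+z=t\}$ the Lebesgue measure of any two of its coordinates. Then
\[
\int T_m(f_1,f_2)f_0=\langle K,\rho\rangle,\qquad \rho(t)=\int_{\Pi_t}FGH .
\]

We identify a measure with its density and write $\mu^u$ for its translate by $u$. Let $U_k$ be the uniform probability on $\{|x|\le2^{-k-1}\}$, and set
\[
V_k=U_k*U_{k+1}*\cdots,\qquad B_{j,k}=U_j*\cdots*U_{k-1}\quad(j<k).
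\]
Thus $V_j=B_{j,k}*V_k$. The density $V_k$ is smooth and even, and it is positive exactly for $|x|<2^{-k}$. Also $B_{j,k}\ge2^{-n}U_j$, since $B_{j,k}$ is the convolution of $U_j$ with a product of even probabilities supported in $\{|x|\le2^{-j-1}\}$.

A \emph{bump of scale $k$} is a function $\phi=\theta*V_{k+5}$, where $\theta$ is real, $\int\theta=0$ and $|\theta|\le2^{-n}U_k$. The two probabilities $V_k\pm\phi=(B_{k,k+5}\pm\theta)*V_{k+5}$ are mixtures of translates of $V_{k+5}$.

Given probabilities $\mu,\nu,\omega$ in the variables $x,y,z$, we regard the three functions as Hilbert--Schmidt operators
\[
F:L^2(\nu)\to L^2(\mu),\quad G:L^2(\omega)\to L^2(\nu),\quad H:L^2(\mu)\to L^2(\omega).
\]
The symbol $\|\cdot\|_q$ is kept for Lebesgue norms. The \emph{cell} $(k,c)$, where $c=(c_1,c_2,c_3)\in\bbR^{3n}$, is the choice $(\mu,\nu,\omega)=(V_k^{c_1},V_k^{c_2},V_k^{c_3})$. For three bumps $\phi_i$ of scale $k$, let $h_i$ be multiplication by $\phi_i^{c_i}/V_k^{c_i}$, which is a self-adjoint contraction. Put $\Lambda(k,c)=\tr(h_1Fh_2Gh_3H)$. Then
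\begin{equation}\label{eq:local}
\int_{c\in\Pi_t}\Lambda(k,c)=\int\rho(t+u)\,(\phi_1*\phi_2*\phi_3)(u)\,du.
\end{equation}

A \emph{path} $\cP$ consists of the following data:
\begin{itemize}
\item finitely many disjoint intervals of integers, called windows;
\item for each window $[j,j']$, a point $t$ with $|t|\le2^{-j}$;
\item for each $k$ in a window, three bumps of scale $k$.
\end{itemize}
Let $t_k$ be the point of the window containing $k$. For a function $g$ of the cell, write
\[
\cP(g)=\sum_k\int_{c\in\Pi_{t_k}}g(k,c).
\]
No constant below depends on the path.

For a trace class operator $M\ge0$, a self-adjoint contraction $h$ and $\lambda>0$, define
\[
L_\lambda(M)=\tr\big(M-\lambda^2\log(1+M/\lambda^2)\big),\quad
I_\lambda(M,h)=\lambda^2\tr\big((M(M+\lambda^2)^{-1}h)^2\big).
\]
Clearly $0\le L_\lambda(M)\le\tr M$ and $L_\lambda(W^*W)=L_\lambda(WW^*)$. The second derivative of $L_\lambda$ at $M$ in a direction $X$ is $\lambda^2\tr(((M+\lambda^2)^{-1}X)^2)$. Inversion reverses the order of operators, and $\tr((AX)^2)$ increases with $A\ge0$. Hence this second derivative is nonnegative and decreases as $M$ increases. For the same reason $I_\lambda$ increases with $M$, and $I_\lambda(2M,h)\le4I_\lambda(M,h)$. We also record that
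\begin{equation}\label{eq:elem}
\int_{\lambda_0}^2\frac{\lambda\,d\lambda}{(\tau+\lambda^2)^2}\gtrsim\frac1{\tau+\lambda_0^2}\qquad(0\le\tau\le4,\ 0<\lambda_0\le1).
\end{equation}

The passage from sparse to weighted bounds is known.

\begin{Proposition}[\cite{CDO,LMO}]\label{prop:w}
If $\vec w\in A_{\vec P,\vec r}$ and $\mathcal S$ is sparse, then
\[
\sum_{Q\in\mathcal S}|Q|\prod_{j=0}^2\langle f_j\rangle_{r_j,Q}\le C\prod_{j=0}^2\|f_j\|_{L^{p_j}(w_j)}.
\]
Here $C$ depends only on $n$, the exponents and an upper bound for $(\ref{eq:w})$.
\end{Proposition}

The next lemma is a variant of the mixed trace estimate in \cite{OA}. Indices are taken modulo $3$.

\begin{Lemma}\label{lem:trace}
Let $X_i:\mathcal H_{i+1}\to\mathcal H_i$ be Hilbert--Schmidt with $\|X_i\|_{\op}\le\gamma$. Let $h_i$ be self-adjoint contractions on $\mathcal H_i$, and let $M_i\ge X_iX_i^*+X_{i-1}^*X_{i-1}$ be of trace class. Then
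\[
|\tr(h_1X_1h_2X_2h_3X_3)|\lesssim\sum_i\int_0^\gamma I_\lambda(M_i,h_i)\,d\lambda.
\]
\end{Lemma}

\begin{proof}
After rotating $X_1$ we may assume that the trace is nonnegative. Let $T$ be the self-adjoint operator on $\bigoplus\mathcal H_i$ with blocks $X_i$ and $X_i^*$, and let $h=\bigoplus h_i$. Then $\tr((Th)^3)$ is six times our trace. Moreover $\|T\|_{\op}\le2\gamma$ and $T^2\le2\bigoplus M_i$.

List the nonzero eigenvalues $\tau_i$ of $T$ by decreasing modulus, with unit eigenvectors $e_i$. Let $T_i$ be the part of $T$ with indices at least $i$. The difference $\tr((T_ih)^3)-\tr((T_{i+1}h)^3)$ equals
\[
3\tau_i\langle hT_{i+1}he_i,T_{i+1}he_i\rangle+3\tau_i^2h_{ii}\langle T_{i+1}he_i,he_i\rangle+\tau_i^3h_{ii}^3,
\]
which is $O(|\tau_i|\,\|T_ihe_i\|^2)$. Hence
\[
\tr((Th)^3)\lesssim\sum_{i\le j}|\tau_i|\tau_j^2|h_{ij}|^2\lesssim\int_0^\gamma I_\lambda(T^2,h)\,d\lambda.
\]
For the last step, integrate the $(i,j)$ term of $I_\lambda$ over $|\tau_i|/4\le\lambda\le|\tau_i|/2$. The monotonicity of $I_\lambda$ finishes the proof.
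\end{proof}

\begin{Lemma}\label{lem:gap}
Let $\Phi(\nu,\omega)\ge0$ satisfy Jensen's inequality in each of the two measures. Put $e(\nu,\omega)=\iint\Phi(\nu^u,\omega^{u'})\,du\,du'$ and $e_k=e(V_k,V_k)$, and suppose that $e_k<\infty$. Then $e_k$ is increasing. If $j\le k$ and $\pi$ is a probability supported in $\{|u|\le2^{1-j}\}$, then
\[
0\le e_k-e(\pi*V_k,V_k)\lesssim e_k-e_{j-3}.
\]
The same holds in the second variable.
\end{Lemma}

\begin{proof}
By Jensen's inequality, convolving either measure with a probability can only decrease $e$. So $e_k$ is increasing, and $g(\pi)=e_k-e(\pi*V_k,V_k)$ is nonnegative and concave, with $g(\pi)\le g(\pi*U_j)$. Now $\pi*U_j\le2^{4n}B_{j-3,k}$. Concavity therefore gives
\[
g(\pi*U_j)\le2^{4n}g(B_{j-3,k})\le2^{4n}(e_k-e_{j-3}).\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:log}
In each cell let $M=G^*G+HH^*$.

{\rm(i)} For every $\lambda>0$ we have $\cP(I_\lambda(M,h_3))\lesssim\|G\|_2^2+\|H\|_2^2$.

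{\rm(ii)} Suppose that $|G|\le\kappa$ and $|H|\le1$, and let $G_k=G1_{A_k}$ for a decreasing sequence of sets $A_k$. In the cells of scale $k$, form $M$ with $G_{k+5}$ in place of $G$. Then
\[
\cP\Big(\int_0^\gamma I_\lambda(M,h_3)\,d\lambda\Big)\lesssim\gamma(\|G\|_2^2+\|H\|_2^2)+\kappa(1+\kappa)\|G\|_1.
\]
The same statements hold after any permutation of the variables.
\end{Lemma}

\begin{proof}
(i) Write $L=L_\lambda$ and $E(\mu,\nu,\omega)=L(M)$. We have $M=W^*W$, where $W=(G,H^*)$ maps $L^2(\omega)$ into $L^2(\nu)\oplus L^2(\mu)$. The operator $WW^*$ is affine in $\omega$, so $E$ is convex in $\omega$. The kernel of $G^*G$ is affine in $\nu$ and that of $HH^*$ is affine in $\mu$, so $E$ is jointly convex in $(\mu,\nu)$. Put
\[
E_k(t)=\int_{c\in\Pi_t}E(V_k^{c_1},V_k^{c_2},V_k^{c_3}).
\]
Let $e_k$ be the sum of the two sequences of Lemma~\ref{lem:gap} for $L(G^*G)$ and $L(HH^*)$. Both $E_k(t)$ and $e_k$ lie between $0$ and $\|G\|_2^2+\|H\|_2^2$.

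We claim that
\begin{equation}\label{eq:second}
|E_k(t+u)+E_k(t-u)-2E_k(t)|\lesssim e_k-e_{j-3}\qquad(j\le k,\ |u|\le2^{1-j}).
\end{equation}
Fix $\omega=V_k^{c_3}$. For $i=0,1$, let $M_i$ be $G^*G$ for $\nu=V_k^{c_2+iu}$, and let $M_i'$ be $HH^*$ for $\mu=V_k^{c_1+iu}$. Let $\bar M$ and $\bar M'$ be the midpoints. Put $g=\frac12(L(M_0)+L(M_1))-L(\bar M)$, and define $g'$ likewise.

Adding a positive operator decreases the Hessian of $L$. Thus the sum of the four numbers $L(M_i+M'_{i'})$ is at most $4L(\bar M+\bar M')+4g+4g'$. By convexity, the two terms with $i=i'$ add up to at least $2L(\bar M+\bar M')$, and so do the other two. Hence these two partial sums differ by at most $4(g+g')$. Integrate over $c\in\Pi_{t-u}$ and apply Lemma~\ref{lem:gap} with $\pi$ uniform on $\{0,u\}$. This gives (\ref{eq:second}).

Next, replacing $\omega$ by $(1+\tau h_3)\omega$, $|\tau|\le1$, turns $WW^*$ into $WW^*+\tau Wh_3W^*\le2WW^*$. The second derivative of $E$ in $\tau$ is therefore at least $\frac14I_\lambda(M,h_3)$. With $B=B_{k,k+5}$, convexity gives
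\begin{align*}
\tfrac18I_\lambda(M,h_3)&\le\tfrac12\sum_\pm E(\mu,\nu,(1\pm h_3)\omega)-E(\mu,\nu,\omega)\\
&\le\iint E(V_{k+5}^{c_1+u'},V_{k+5}^{c_2-u'},V_{k+5}^{c_3+u})\,dB(u')\,dB(u)-E(\mu,\nu,\omega).
\end{align*}
Integrate over $\Pi_t$. Since $B$ is even, (\ref{eq:second}) yields
\begin{equation}\label{eq:step}
0\le\tfrac18\int_{\Pi_t}I_\lambda(M,h_3)\le E_{k+5}(t)-E_k(t)+C(e_{k+5}-e_{k-3}).
\end{equation}
In particular the numbers
\[
d_k=E_{k+5}(0)-E_k(0)+2C(e_{k+5}-e_{k-3})
\]
are at least $C(e_{k+5}-e_{k-3})$, and $\sum_kd_k\lesssim\|G\|_2^2+\|H\|_2^2$.

Consider a window $[j,j']$ with point $t$. Sum (\ref{eq:step}) over the window, once for $t$ and once for $-t$. After telescoping, only the sums $E_k(t)+E_k(-t)$ at five initial and five final scales remain. By (\ref{eq:second}) each of them equals $2E_k(0)+O(e_{j'+5}-e_{j-3})$. So the window contributes $O(\sum_{k=j}^{j'}d_k)$, and (i) follows.

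(ii) We repeat the proof with $L=\int_0^\gamma L_\lambda\,d\lambda$. Its derivative with respect to $G$ in a direction $\dot G$ is $2\,\mathrm{Re}\tr(\Psi(M)G^*\dot G)$, where
\[
\Psi(\tau)=\int_0^\gamma\frac{\tau\,d\lambda}{\tau+\lambda^2}\le2\sqrt\tau.
\]
Thus $\Psi(M)=DW$ with $\|D\|_{\op}\le2$. The rows of $G$ have norm at most $\kappa$, and the columns of $W$ have norm at most $1+\kappa$. So the kernel of $G\Psi(M)=GDW$ is bounded by $2\kappa(1+\kappa)$.

Put $v_k=4\kappa(1+\kappa)\|G-G_k\|_1$. It follows that, for $j<k$, replacing $G_j$ by $G_k$ changes each integrated energy by at most $v_k-v_j$. Define $E_k$ and $e_k$ with $G_k$, and add $2v_k$ to $e_k$. Then (\ref{eq:second}) and (\ref{eq:step}) remain true. Indeed, we prove each of them with the function belonging to its finest scale, and then change the function at the coarser scales. The summation is the same as before.
\end{proof}

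\begin{Lemma}\label{lem:mixed}
Let $0<\delta\le a,b\le1$ and $|F|,|G|\le1$. Let $F_k=F1_{A_k}$ for a decreasing sequence of sets $A_k$. Suppose that for all $x,y$ and all translates $\mu,\nu$ of $V_k$,
\begin{equation}\label{eq:schur}
\int|F_k(x,y')|\,d\nu(y')\le a,\qquad\int|F_k(x',y)|\,d\mu(x')\le b.
\end{equation}
Then, for every $\epsilon>0$,
\[
\cP(\|F_{k+5}h_2G\|_{\HS}^2)\lesssim\delta^{-\epsilon}a\,(\|F\|_1+b\|G\|_1).
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: the energies.} Fix $0<\sigma\le1/2$, and let $\mu,\nu$ be mixtures of translates of $V_k$. By Schur's test, $X=\sigma(ab)^{-1}F_k^*F_k$ has norm at most $\sigma$ on $L^2(\nu)$ and on $L^\infty$. Put $R=(1-X)^{-1}$ and
\[
\cR(\mu,\nu,\omega)=\tr(RGG^*)=\int\langle RG(\cdot,z),G(\cdot,z)\rangle_{L^2(\nu)}\,d\omega(z).
\]
This is affine in $\omega$. The number $\langle Rg,g\rangle$ is the maximum over $v$, attained at $v=Rg$, of
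\[
\int(2\,\mathrm{Re}\,g\bar v-|v|^2)\,d\nu+\frac\sigma{ab}\int\Big|\int F_k(x,y)v(y)\,d\nu(y)\Big|^2d\mu(x).
\]
Keeping $v$ fixed shows that $\cR$ satisfies Jensen's inequality in $\mu$ and in $\nu$. It also shows that, when $(1\pm h)\nu$ are again such mixtures,
\begin{equation}\label{eq:ygain}
\tfrac12\sum_\pm\cR(\mu,(1\pm h)\nu,\omega)-\cR(\mu,\nu,\omega)\ge\frac\sigma{ab}\|F_khRG\|_{\HS}^2.
\end{equation}
Since $|RG(\cdot,z)|\le2$, the resolvent identity shows that replacing $F_k$ by another function $F'$ obeying (\ref{eq:schur}) changes $\cR$ by at most $4b^{-1}\|F_k-F'\|_{L^1(\mu\times\nu)}$.

We use two more energies. With $\lambda_0=\delta^3$, they are
\[
S=\int_{\lambda_0}^2L_\lambda(GG^*)\frac{d\lambda}\lambda,\qquad N=\|F_k^*F_k\|_{\HS}^2.
\]
Both are convex in each of their two measures. A change of the function changes $N$ by at most four times its $L^1(\mu\times\nu)$ norm. Put $\tilde V_k=V_k*V_k$. Let $S_k$ and $N_k$ be the integrals of $S$ and $N$ over all translates of $(\nu,\omega)=(V_k,V_k)$ and $(\mu,\nu)=(\tilde V_k,V_k)$, respectively. For a large constant $C_1$ set
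\[
Z_k=C_1\big(S_k+N_k+8b^{-1}\|F-F_k\|_1\big).
\]
This sequence is increasing, and $Z_k\lesssim\Xi:=\log(2/\delta)\|G\|_1+b^{-1}\|F\|_1$.

\emph{Step 2: comparison of two scales.} Define
\[
\bR(\mu,\nu,\omega)=\int_{c\in\Pi_0}\cR(\mu^{c_1},\nu^{c_2},\omega^{c_3}).
\]
A translation has the same effect on $\bR$ in each of the three slots. So for any probability $\pi$, Jensen's inequality gives
\begin{equation}\label{eq:move}
\bR(\pi*\mu,\nu,\omega)\le\bR(\mu,\nu,\pi*\omega),\qquad\bR(\mu,\pi*\nu,\omega)\le\bR(\mu,\nu,\pi*\omega).
\end{equation}
Let $\bR_k(t)=\bR(\tilde V_k,V_k,V_k^t)$, formed with $F_k$. It lies between $0$ and $2\|G\|_1$. For $j<k$ let $B=B_{j,k}$, and put, with the function $F_k$ throughout,
\begin{align*}
D'&=\bR(\tilde V_j,V_k,B*V_j^t)-\bR(\tilde V_j,V_j,V_j^t),\\
D''&=\bR(\tilde V_k,V_k,B^{*3}*V_j^t)-\bR(\tilde V_j,V_k,B*V_j^t).
\end{align*}
Both are nonnegative by (\ref{eq:move}). Write $D_{j,k}(t)=D'+D''$. We claim that
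\begin{equation}\label{eq:two}
|\bR_k(t)-\bR_j(t)-D_{j,k}(t)|\le\tfrac12D_{j,k}(t)+Z_k-Z_{j-3}.
\end{equation}

Fix $c\in\Pi_0$ and $\nu=V_k^{c_2}$, and let $u$ be random with law $B*B$. Let $X_u,R_u$ correspond to $\mu=\tilde V_k^{c_1+u}$, and let $\Gamma_u=GG^*$ correspond to $\omega=V_k^{c_3+t-u}$. Put
\[
X=\bbE X_u,\quad R=(1-X)^{-1},\quad\Gamma=\bbE\Gamma_u,\quad P_u=R_u-R.
\]
The integral of $\bbE\tr(R_u\Gamma_u)$ over $\Pi_0$ is $\bR_k(t)$, and that of $\bbE\tr(P_u\Gamma)$ is $D''$. Hence $\bR_k(t)-\bR_j(t)-D_{j,k}(t)$ is the integral of $\bbE\tr(P_u(\Gamma_u-\Gamma))$, up to an error $4b^{-1}\|F_j-F_k\|_1$.

Let $\Delta_u=X_u-X$. We have $1\le R,R_u\le2$ and
\[
P_u=R_u\Delta_uR=R\Delta_uR+R\Delta_uR_u\Delta_uR.
\]
Therefore $\|P_u\|_{\op}\le1$, $\|P_u\|_{\HS}\le4\|\Delta_u\|_{\HS}$ and $\bbE P_u^2\le2\bbE P_u$. Put $Y=(\Gamma+\lambda_0^2)^{1/2}$ and $Y_u=(\Gamma_u+\lambda_0^2)^{1/2}-Y$. Then $\Gamma_u-\Gamma=Y_uY+YY_u+Y_u^2$, and so
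\begin{align*}
\bbE|\tr(P_u(\Gamma_u-\Gamma))|&\le\tfrac14\bbE\|P_uY\|_{\HS}^2+5\bbE\|Y_u\|_{\HS}^2\\
&\le\tfrac12\bbE\tr(P_u\Gamma)+4\lambda_0^2\bbE\|\Delta_u\|_{\HS}^2+5\bbE\|Y_u\|_{\HS}^2.
\end{align*}
The first term integrates to $\frac12D''$. Since $\lambda_0\le ab$, the second is at most four times the Jensen gap of $N$ between $\tilde V_k$ and $\tilde V_j$.

For the third term write $S=\tr\chi(\Gamma)$. By (\ref{eq:elem}), $\chi''(\tau)\gtrsim(\tau+\lambda_0^2)^{-1}$ on $[0,1]$. Thus, for $\tau,\tau'\in[0,1]$,
\[
\chi(\tau')-\chi(\tau)-\chi'(\tau)(\tau'-\tau)\gtrsim\Big(\sqrt{\tau'+\lambda_0^2}-\sqrt{\tau+\lambda_0^2}\Big)^2.
\]
Apply this to each pair of eigenvalues of $\Gamma$ and $\Gamma_u$, and sum with the squared inner products of the eigenvectors as weights. We get
\[
\bbE\|Y_u\|_{\HS}^2\lesssim\bbE\tr\chi(\Gamma_u)-\tr\chi(\Gamma).
\]
By Lemma~\ref{lem:gap} with $\pi=B*B$, the integral of the right side is $O(S_k-S_{j-3})$. This proves (\ref{eq:two}) when $C_1$ is large.

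\emph{Step 3: moving the point.} Since $\cR$ is affine in $\omega$, we have $D_{j,k}(t)=\int g\,dV_j^t$. Here $g(z)$ is defined like $D_{j,k}(t)$, with the point mass at $z$ in place of $V_j^t$. It is nonnegative by (\ref{eq:move}). Another use of (\ref{eq:move}) gives
\[
D_{j-6,k}(0)\ge\int g\,d(B_{j-6,j}^{*3}*V_{j-6}).
\]
The last density is $\gtrsim2^{jn}$ on $\{|z|\le2^{5-j}\}$. Consequently
\begin{equation}\label{eq:dom}
D_{j,k}(t)\lesssim D_{j-6,k}(0)\qquad(|t|\le2^{4-j}).
\end{equation}

Put $d_k=\bR_{k+1}(0)-\bR_k(0)+2(Z_{k+1}-Z_{k-3})$. By (\ref{eq:two}), $d_k\ge Z_{k+1}-Z_{k-3}$, and clearly $\sum_kd_k\lesssim\Xi$. For a window $[j,j']$ with point $t$, (\ref{eq:two}) and telescoping give
\[
\sum_{k=j}^{j'}D_{k,k+5}(t)\le2\sum_{i=0}^4\big(\bR_{j'+1+i}(t)-\bR_{j+i}(t)\big)+C(Z_{j'+5}-Z_{j-3}).
\]
To each of the five differences apply (\ref{eq:two}), then (\ref{eq:dom}), then (\ref{eq:two}) at the point $0$. The result is $O(\sum_{k=j-6}^{j'+4}d_k)$. The enlarged windows have bounded overlap, so $\sum_kD_{k,k+5}(t_k)\lesssim\Xi$.

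\emph{Step 4: removing the resolvent.} Since $V_k\lesssim\tilde V_k$, we may use $\mu=\tilde V_k^{c_1}$ in all cells. By (\ref{eq:ygain}) and Jensen's inequality, the part $D'$ of $D_{k,k+5}(t_k)$ controls the mixed product. This gives
\begin{equation}\label{eq:res}
\cP(\|F_{k+5}h_2RG\|_{\HS}^2)\lesssim\sigma^{-1}ab\,\Xi.
\end{equation}
The corresponding two-point gap of $N$ equals $\|F_{k+5}h_2F_{k+5}^*\|_{\HS}^2$. Telescoping $N_k$ therefore gives $\cP(\|F_{k+5}h_2F_{k+5}^*\|_{\HS}^2)\lesssim\|F\|_1$.

Fix an integer $\ell>4/\epsilon$ and let $\sigma_0=\delta^{2/\ell}/(2\ell)$. Put $X=\sigma_0(ab)^{-1}F_{k+5}^*F_{k+5}$ and $R_i=(1-iX)^{-1}$ for $1\le i\le\ell$. Partial fractions give
\[
1=\sum_{i=1}^\ell(-1)^{i-1}\binom\ell iR_i+(-1)^\ell\,\ell!\,X^\ell R_1\cdots R_\ell.
\]
Insert this identity between $h_2$ and $G$. The terms of the sum are estimated by (\ref{eq:res}) with $\sigma=i\sigma_0$. The last term has Hilbert--Schmidt norm
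\[
\lesssim\sigma_0^\ell(ab)^{-1/2}\|F_{k+5}h_2F_{k+5}^*\|_{\HS}\le\delta\|F_{k+5}h_2F_{k+5}^*\|_{\HS}.
\]
Since $\delta^2\le a$, the lemma follows.
\end{proof}

All of our theorems rest on the following two estimates.

\begin{Lemma}\label{lem:key}
Let $F,G,H$ be bounded functions with bounded support.

{\rm(a)} Let $\mathcal G$ be the set of cells in which $F,G,H$ have operator norm at most $\gamma$. Then
\[
\cP(1_{\mathcal G}|\Lambda|)\lesssim\gamma\,(\|F\|_2^2+\|G\|_2^2+\|H\|_2^2).
\]

{\rm(b)} If $|F|,|G|,|H|\le1$, $0<\delta\le1$ and $\epsilon>0$, then
\[
\cP(|\Lambda|)\lesssim\delta^{-\epsilon}\Theta,\qquad\Theta:=\|F\|_1+\delta\|G\|_1+\delta\|H\|_1.
\]
The same holds with the roles of the functions permuted.
\end{Lemma}

\begin{proof}
Part (a) is immediate from Lemmas~\ref{lem:trace} and~\ref{lem:log}(i).

For (b) we use a maximal function of Nagel--Stein type \cite{NS}. With $C_0=\|V_0\|_\infty$ and $k$ running through the windows, put
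\[
\mathcal Ng(u)=C_0\sup_k\ \sup_{i\le k+5}2^{in}\int_{|x-u-t_k|\le2^{7-i}}|g(x)|\,dx.
\]
It has weak type $(1,1)$, uniformly in the path. Indeed, suppose that $\mathcal Ng(u)>\alpha$. Then $u+t_k\in CQ$ for some $k$ and some maximal dyadic cube $Q$ on which $|g|$ has average greater than $\alpha/C$, and the side of $Q$ is $2^{-i}$ with $i\le k+5$. The windows contained in $[i-5,\infty)$ have $|t_k|\le2^{5-i}$, and at most one other window meets $[i-5,\infty)$. So each $Q$ accounts for a set of points $u$ of measure $O(|Q|)$.

We may assume that $\delta$ is a power of $2$. After multiplying $F$ by a small constant, we may also assume that $\mathcal N\le1$ on all its rows and columns. Write $G=\sum_bG^b$, the sum being over the powers of two $b\in[\delta,1]$. The function $G^b$ is the restriction of $G$ to the points $(y,z)$ for which $b$ is the least such power with $\mathcal N(F(\cdot,y))(-y-z)\le b$. Split $H=\sum_aH^a$ in the same way, using $\mathcal N(F(x,\cdot))(-x-z)$. The weak type bound gives
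\[
b\|G^b\|_1+a\|H^a\|_1\lesssim\Theta.
\]
There are $O(\log^2(2/\delta))$ pairs $(a,b)$, so it suffices to treat one of them. We rename $G^b,H^a$ as $G,H$.

Let $A_k$ be the set of $(x,y)$ such that, for every $i\le k$,
\[
C_02^{in}\int_{|y'-y|\le2^{1-i}}|F(x,y')|\,dy'\le a,\qquad C_02^{in}\int_{|x'-x|\le2^{1-i}}|F(x',y)|\,dx'\le b.
\]
The functions $F_k=F1_{A_k}$ satisfy (\ref{eq:schur}). On the support of a cell of the path we have $|x+y+z-t_k|\le3\cdot2^{-k}$. If $G(y,z)H(z,x)\ne0$ at such a point, then $(x,y)\in A_{k+5}$. So in $\Lambda(k,c)$ we may replace $F$ by $F_{k+5}$.

Let $\lambda_0=\delta^3$ and $M=bG^*G+aHH^*$, and put
\[
J=\int_0^\infty e^{-2\lambda_0^2u}e^{-uM}h_3e^{-uM}\,du,\qquad Y=MJ.
\]
Then $h_3=Y+Y^*+2\lambda_0^2J$. In an eigenbasis of $M$, with eigenvalues $\tau_i\le2$, (\ref{eq:elem}) gives
\[
\tr(YMY^*)=\sum_{i,j}\frac{\tau_i^2\tau_j|(h_3)_{ij}|^2}{(\tau_i+\tau_j+2\lambda_0^2)^2}\lesssim\int_{\lambda_0}^2I_\lambda(M,h_3)\frac{d\lambda}\lambda.
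\]
Hence Lemma~\ref{lem:log}(i) yields
\[
\cP\big(a\|YH\|_{\HS}^2+b\|GY^*\|_{\HS}^2\big)\lesssim\log(2/\delta)\,\Theta.
\]
The contributions of $Y$ and $Y^*$ to $\Lambda$ are at most
\[
\|F_{k+5}h_2G\|_{\HS}\|YH\|_{\HS}+\|Hh_1F_{k+5}\|_{\HS}\|GY^*\|_{\HS}.
\]
By the Cauchy--Schwarz inequality, Lemma~\ref{lem:mixed} and its transpose, their sum along the path is $O(\delta^{-\epsilon}\Theta)$.

It remains to treat $J$. Fix $u>0$, and let $\gamma=\min(1,u^{-1/2})$ and $\kappa=\gamma(ab)^{-1/2}$. The operators
\[
\kappa F_{k+5},\qquad\sqrt b\,Ge^{-uM},\qquad\sqrt a\,e^{-uM}H
\]
have norm at most $\gamma$. Lemma~\ref{lem:trace} applies to them with the majorants
\[
\kappa^2F_{k+5}F_{k+5}^*+aH^*H,\qquad\kappa^2F_{k+5}^*F_{k+5}+bGG^*,\qquad M.
\]
Use Lemma~\ref{lem:log}(ii) for the first two and Lemma~\ref{lem:log}(i) for the third, and divide by $\gamma$. Since $\kappa\le\gamma/\delta$, we obtain
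\[
\cP\big(|\tr(h_1F_{k+5}h_2Ge^{-uM}h_3e^{-uM}H)|\big)\lesssim\Theta+\gamma\delta^{-3}\|F\|_1.
\]
The mean of $\gamma$ for the probability $2\lambda_0^2e^{-2\lambda_0^2u}du$ is $O(\lambda_0)=O(\delta^3)$. So the term with $J$ contributes $O(\Theta)$.
\end{proof}

We now connect these estimates with (\ref{eq:hor}). Let $P(X)=60\int_0^Xu^3(1-u)^2du$ and $\varphi_k=P(V_{k+3})$, where powers are convolution powers. These are the $L^1$ dilates of an even function $\varphi_0\in C_c^\infty$ with integral $1$. Put $\rho_k=\rho*\varphi_k$ and
\[
\mathcal O(\rho)=\sup\sum_i|\rho_{k_i}(t_i)-\rho_{j_i}(0)|.
\]
The supremum is over finite families of disjoint integer intervals $[j_i,k_i]$ and points with $|t_i|\le2^{-j_i}$.

Take a smooth $\zeta\ge0$ that equals $1$ for $|t|\le1/2$ and is supported in $\{|t|\le1\}$. Put $\zeta_j=\zeta(2^j\cdot)$, $\beta_j=\zeta_j/\int\zeta_j$ and $\alpha_j=\langle K,\zeta_j\rangle$. Then $|\alpha_j|\lesssim\|m\|_\infty$. The functions
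\[
K_j=K(\zeta_j-\zeta_{j+1})-\alpha_j\beta_j+\alpha_{j+1}\beta_{j+1}
\]
have integral zero and are supported in $\{|t|\le2^{-j}\}$. For $\rho\in C_c^\infty$ we have $\langle K,\rho\rangle=\sum_j\int K_j\rho$, because the Fourier transform of $\zeta_j(\rho-\rho(0))$ tends to $0$ in $L^1$ as $j\to\infty$.

\begin{Lemma}\label{lem:dual}
If $\rho$ is bounded, then $\sum_j|\int K_j\rho|\lesssim[K]\,\mathcal O(\rho)$.
\end{Lemma}

\begin{proof}
Let $\omega_j(h)=\sup_{|y|\le h}\|K_j(\cdot-y)-K_j\|_1$. We first note that
\begin{equation}\label{eq:mod}
\|K_j\|_1\lesssim[K],\qquad\sum_{j\le l}\omega_j(2^{-l})\lesssim[K]\quad\text{for every }l.
\end{equation}
For the first bound, write $K=K*\beta_{j+4}+(K-K*\beta_{j+4})$ on the annulus $2^{-j-2}\le|t|\le2^{-j}$. The first term is $O(2^{jn}\|m\|_\infty)$, and the second is controlled by (\ref{eq:hor}). For the second bound, the triangle inequality shows that $\omega_j(h)$ is at most a constant times the mean of $\|K_j(\cdot-y)-K_j\|_1$ over $|y|\le2h$. For fixed $y$, the sum over $j\le l-5$ is controlled by (\ref{eq:hor}) and a geometric series coming from the cutoffs. The remaining five terms are covered by the first bound.

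We may assume that $\mathcal O(\rho)<\infty$. Let $\mathcal O_l$ be the same supremum, restricted to intervals in $(-\infty,l]$, and put $d_l=\mathcal O_l-\mathcal O_{l-1}\ge0$. Then $\sum_ld_l\le\mathcal O(\rho)$, and
\begin{equation}\label{eq:control}
|\rho_k(t)-\rho_i(0)|\le\sum_{l=i}^kd_l\qquad(i\le k,\ |t|\le2^{-i}).
\end{equation}

Fix $j$ with $K_j\ne0$ and write $\omega=\omega_j$. Let $k_0=j$, and let $k_{\nu+1}$ be the least $k$ with $\omega(2^{-k})\le\frac12\omega(2^{-k_\nu})$. Since $\omega(2h)\le2\omega(h)$,
\begin{equation}\label{eq:geom}
\sum_{\nu:\,k_{\nu+1}\ge l}\omega(2^{-k_\nu})\lesssim\omega(2^{-l}).
\end{equation}
Choose a Schwartz function $\sigma_0$ of integral $1$ whose Fourier transform is supported in a ball on which $|\widehat{\varphi_0}|\ge1/2$. Let $\sigma_i$ be its $L^1$ dilates. For $i\le k$ we have $\sigma_i=\sigma_{i,k}*\varphi_k$, where $\int\sigma_{i,k}=1$ and $\int|\sigma_{i,k}(y)|(1+2^i|y|)^2dy\lesssim1$. Telescoping $K_j*\sigma_{k_\nu}$ gives $K_j=\sum_{\nu\ge0}g_\nu*\varphi_{k_{\nu+1}}$ in $L^1$, where
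\[
g_0=K_j*\sigma_{k_1,k_1},\qquad g_\nu=K_j*(\sigma_{k_{\nu+1},k_{\nu+1}}-\sigma_{k_\nu,k_{\nu+1}})\quad(\nu\ge1).
\]
These functions satisfy
\[
\int g_\nu=0,\qquad\int|g_\nu(t)|(1+2^j|t|)\,dt\lesssim\omega(2^{-k_\nu}).
\]
For $\nu=0$ this follows from $\|K_j\|_1\le\omega(2^{-j})$. For $\nu\ge1$ the convolving function has integral zero, so $g_\nu$ is a superposition of the differences $K_j(\cdot-y)-K_j$. We then use $\omega(|y|)\le(1+2^{k_\nu}|y|)\,\omega(2^{-k_\nu})$.

By (\ref{eq:control}), for $k\ge j$ the difference $|\rho_k(t)-\rho_j(0)|$ is at most twice the sum of those $d_l$ with $l\le k$ and $2^{-l}\le2\max(|t|,2^{-j})$. Therefore
\[
\Big|\int g_\nu\,\rho_{k_{\nu+1}}\Big|\lesssim\omega(2^{-k_\nu})\sum_{l\le k_{\nu+1}}d_l\min(1,2^{l-j}).
\]
Summing in $\nu$ with (\ref{eq:geom}) gives
\[
\Big|\int K_j\rho\Big|\lesssim\sum_ld_l\min(1,2^{l-j})\,\omega_j(2^{-l}).
\]
Now sum in $j$ and use (\ref{eq:mod}).
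\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hor}]
Let $|f_j|\le1_{E_j}$ for bounded sets $E_j$ of positive measure. By Lemma~\ref{lem:key}(b) with $\delta=\min|E_j|/\max|E_j|$, every path satisfies
\[
\cP(|\Lambda|)\lesssim\Theta':=(\min|E_j|)^{1-\epsilon}(\max|E_j|)^\epsilon.
\]
We show that $\mathcal O(\rho)\lesssim\Theta'$. With $v_\tau=(1-\tau)V_{k+3}+\tau V_{k+4}$, the definition of $P$ gives
\[
\varphi_{k+1}-\varphi_k=60\int_0^1\big((V_{k+4}-V_{k+3})*v_\tau\big)*(v_\tau-v_\tau*v_\tau)^{*2}\,d\tau.
\]
Each of the three factors has the form $\theta*V_{k+5}$, where $\theta$ has integral zero, is $O(2^{kn})$ and is supported in $\{|x|\le2^{-k-2}\}$. So each is a bounded multiple of a bump of scale $k$. Put $\Delta_k=\rho_{k+1}-\rho_k$. By (\ref{eq:local}), for any family in the definition of $\mathcal O$,
\[
\sum_i|\rho_{k_i}(t_i)-\rho_{j_i}(t_i)|\le\sum_i\sum_{k=j_i}^{k_i}|\Delta_k(t_i)|\lesssim\Theta'.
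\]

Since $\rho$ is integrable, $\rho_j=\sum_{\nu\ge1}\Delta_{j-\nu}$. We claim that
\[
\sum_i|\Delta_{j_i-\nu}(t_i)-\Delta_{j_i-\nu}(0)|\lesssim2^{-\nu}\Theta'.
\]
For $\nu=1$, estimate the two terms separately, using the windows $\{j_i-1\}$. For $\nu\ge2$, observe that the $\theta$ in the first factor is smooth. Its difference with its translate by $t_i$ therefore gives $O(2^{-\nu})$ times a bump of scale $j_i-\nu$. These scales are distinct, so a path with all points equal to $0$ gives the claim. Thus $\mathcal O(\rho)\lesssim\Theta'$.

Since $\epsilon$ is arbitrary, Lemma~\ref{lem:dual} now shows that
\[
\Big|\sum_{|j|\le j_0}\int K_j\rho\Big|\lesssim[K]\prod_j|E_j|^{1/p_j}
\]
for every H\"older triple with $1<p_j<\infty$, uniformly in $j_0$. Restricted type bounds on an open set of H\"older triples imply strong type bounds on that set \cite[Chapter 3]{Th}. Letting $j_0\to\infty$ for smooth functions proves the theorem.
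\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
We use Calder\'on's transference. For $u\in\bbR^d$, apply the dual form of Theorem~\ref{thm:hor} to the three functions $f_j(u+Ax+By)1_{\{|x|,|y|\le R\}}$. Integrate in $u$, use H\"older's inequality and divide by $(2R)^{2n}$. On the left we get the desired form, with $K$ multiplied by a factor that tends boundedly to $1$ as $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:w} and duality, only (\ref{eq:sparse}) needs proof. Let $[m]_s=1$ and $\theta_j=1/r_j$. Decreasing the $r_j$ if necessary, we may assume that $\sum\theta_j>1$. By (\ref{eq:range}),
\begin{equation}\label{eq:theta}
\theta_j=\frac\vartheta2+(1-\vartheta)\tau_j,\qquad0<\vartheta<\frac sn,\quad\tau_j>0,\quad\sum\tau_j=1,
\end{equation}
where $\vartheta=2(\sum\theta_j-1)$. Put $1/q=1-\vartheta$. The inequalities of H\"older and of Loomis--Whitney, combined with the weights $1-\vartheta$ and $\vartheta$, give
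\begin{equation}\label{eq:single}
\int_{\bbR^{3n}}|\kappa(x+y+z)FGH|\le\|\kappa\|_q\|F\|_{r_0}\|G\|_{r_1}\|H\|_{r_2}.
\end{equation}

\emph{Step 1: decomposition of the symbol.} Let $\phi_k$ be the bump of scale $k$ with $\theta=2^{-2n}(U_{k+1}-U_k)$. Its Fourier transform has no zero on a small punctured ball of radius comparable to $2^k$. A Littlewood--Paley decomposition gives $K=\sum_k\kappa_k*\phi_k^{*3}$, where the functions $\widehat{\kappa_k}(2^k\cdot)$ are bounded in $H^s$ and supported in a fixed annulus. It suffices to treat a finite range of $k$, uniformly in that range. Indeed, the partial sums converge on smooth functions and are uniformly bounded by Theorem~\ref{thm:hor}.

The functions $2^{-kn}\kappa_k(2^{-k}t)(1+|t|)^s$ are bounded in $L^2$. They are also bounded in $L^\infty$, because $\kappa_k$ is band limited. For $l\ge1$ let $\kappa_{k,l}$ be the restriction of $\kappa_k$ to $2^{l-k-1}<|t|\le2^{l-k}$, and for $l=0$ its restriction to $|t|\le2^{-k}$. With $\beta=s-n\max(\vartheta,1/2)>0$,
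\begin{equation}\label{eq:kappa}
\|\kappa_{k,l}\|_1+2^{(l-k)n\vartheta}\|\kappa_{k,l}\|_q\lesssim2^{-\beta l}.
\end{equation}
By (\ref{eq:local}), it is enough to bound, for each fixed $l$, the quantity
\begin{equation}\label{eq:fixedl}
\sum_k\int_{\bbR^{3n}}|\kappa_{k,l}(t)|\,|\Lambda(k,c)|\,dc,\qquad t=c_1+c_2+c_3,
\end{equation}
by $C(l+1)2^{-\beta l}$ times a sparse form.

\emph{Step 2: stopping cubes.} Start with all dyadic cubes in $\bbR^{2n}$ of one side larger than every $2^{l-k}$. Given a selected cube $Q_0$, select the maximal dyadic $Q\subset Q_0$ such that
\[
\langle f_j\rangle_{r_j,15Q}>A\langle f_j\rangle_{r_j,15Q_0}\quad\text{for some }j.
\]
For large $A$ these cubes cover at most half of $Q_0$. Hence the dilates $15Q_0$ of the selected cubes form a sparse family. The corona of $Q_0$ consists of the dyadic cubes whose smallest selected ancestor is $Q_0$.

Assign a cell $(k,c)$ to the dyadic cube $Q$ of side $2^{l-k}$ that contains $(c_1,c_2)$. The number $\Lambda(k,c)$ involves $f_0,f_1,f_2$ only on the cubes of radius $2^{1-k}$ centred at
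\[
\xi_0=(c_1,c_2),\qquad\xi_1=(c_1-t,c_2),\qquad\xi_2=(c_1,c_2-t).
\]
These centres lie in $3Q$, and the cubes lie in $7Q$. Let $a_{j,k}(\xi)$ be the $L^{r_j}$ average of $f_j$ on the cube of radius $2^{1-k}$ centred at $\xi$. By (\ref{eq:single}), $|\Lambda(k,c)|\lesssim\prod_ja_{j,k}(\xi_j)$.

Fix $Q_0$. We may assume that $f_j$ is supported in $15Q_0$ and that $\langle f_j\rangle_{r_j,15Q_0}=1$. We must show that the cells assigned to its corona contribute $O((l+1)2^{-\beta l}|Q_0|)$ to (\ref{eq:fixedl}). Let $A'$ be a large multiple of $A$. Call a cell good if $a_{j,k}(\xi_j)\le A'$ for all $j$, and bad otherwise.

\emph{Step 3: bad cells.} Let $b_{j,k}(\xi)=a_{j,k}(\xi)$ if this number exceeds $A'$ and $\xi\in3Q$ for some corona cube $Q$ of side $2^{l-k}$. Otherwise let $b_{j,k}(\xi)=0$. Let $X_k$ be the union of the cubes of radius $2^{1-k}$ centred where $b_{j,k}\ne0$.

No point lies in both $X_k$ and $X_{k'}$ with $k'\ge k+l$. Such a point would lie in $7Q'$ for a corona cube $Q'$ of side at most $2^{-k}$. The ancestor $Q''$ of $Q'$ with side $2^{-k}$ also belongs to the corona. The cube of radius $2^{1-k}$ in $X_k$ that contains the point then lies in $15Q''$. So its average is $O(A)$, a contradiction. It follows that
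\begin{equation}\label{eq:bad}
\sum_k\int b_{j,k}^{r_j}\le\sum_k\int_{X_k}|f_j|^{r_j}\lesssim(l+1)|Q_0|.
\end{equation}

On a bad cell, $|\Lambda|\lesssim\prod_{j\in S}b_{j,k}(\xi_j)$ for a nonempty set $S$ of indices. Suppose that $S$ has one or two elements. Since $\theta_i+\theta_j<1$ and the factors exceed $1$, the product is at most $\sum_jb_{j,k}(\xi_j)^{r_j}$. Integrate for fixed $t$, and use (\ref{eq:kappa}) and (\ref{eq:bad}).

Suppose that $S$ has three elements. By (\ref{eq:single}) and (\ref{eq:kappa}), the contribution of one corona cube $Q$ is
\[
\lesssim2^{-\beta l}|Q|\prod_j\Big(\frac1{|Q|}\int_{3Q}b_{j,k}^{r_j}\Big)^{\theta_j}\lesssim2^{-\beta l}\sum_j\int_{3Q}b_{j,k}^{r_j}.
\]
The last step holds because each bracket is $O(1)$ and $\sum\theta_j\ge1$. Again (\ref{eq:bad}) gives the required bound.

\emph{Step 4: good cells.} Write $f_j=\sum_{i\ge0}2^ig_{j,i}$, where $|g_{j,i}|\le1$ and $g_{j,i}$ is supported in $\{|f_j|>2^{i-1}\}$ for $i\ge1$. Fix $i_0,i_1,i_2$ and put $\alpha_j=2^{-i_jr_j}$. Then $\|g_{j,i_j}\|_1\lesssim\alpha_j|Q_0|$. In every good cell, the operator belonging to $g_{j,i_j}$ has norm $O(\alpha_j^{1/2})$.

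Restrict $k$ to a residue class modulo $l+1$. Any points $|t_k|\le2^{l-k}$ then belong to a path with the windows $[k-l,k]$. Apply Lemma~\ref{lem:key}(a) to the functions $\alpha_j^{-1/2}g_{j,i_j}$, and Lemma~\ref{lem:key}(b) with $\delta=\min\alpha_j$. Together with the $L^1$ bound in (\ref{eq:kappa}), they show that the functions $g_{j,i_j}$ contribute
\[
\lesssim(l+1)2^{-\beta l}|Q_0|\min\Big\{(\alpha_0\alpha_1\alpha_2)^{1/2},\ \min_j\alpha_j^{1-\epsilon}\Big\}.
\]
For small $\epsilon$, the numbers $\theta_j+2\epsilon$ also have a representation (\ref{eq:theta}). Taking the corresponding geometric mean, we see that the minimum is at most $\prod_j\alpha_j^{\theta_j+\epsilon}$. Since $2^{i_j}\alpha_j^{\theta_j}=1$, the sum over $i_0,i_1,i_2$ converges.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
For the first assertion we may assume that $\sum1/r_j>1$. Fix a unit vector $e$, and for large $R$ let $K(t)=R^{-s}\check\psi(t-Re)$. Then $[m]_s\lesssim1$. Let $X,Y$ be small cubes centred at $0$, and let $Z$ be a small cube centred at $Re$. Take for $F,G,H$ the indicators of $X\times Y$, $Y\times Z$ and $Z\times X$.

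The left side of (\ref{eq:sparse}) is $\gtrsim R^{-s}|X||Y||Z|$. Only cubes of side $\gtrsim R$ meet the supports of all three $f_j$. So the right side is
\[
\lesssim R^{2n(1-\sum1/r_j)}(|X||Y|)^{1/r_0}(|Y||Z|)^{1/r_1}(|Z||X|)^{1/r_2}.
\]
Shrinking one of the three cubes gives the conditions on pairs. Letting $R\to\infty$ gives the condition on the sum.

For the second assertion let $m(\xi)=\psi(\xi)e^{-i\pi R\,\xi\cdot\xi}$, so that $[m]_s\lesssim R^s$. By stationary phase, for a unimodular constant $c_n$,
\[
K(t)=c_nR^{-n/2}e^{i\pi t\cdot t/R}\big(\psi(t/R)+O(R^{-1})\big).
\]
With $t=x+y+z$, the function $e^{-i\pi t\cdot t/R}$ factors as $F(x,y)G(y,z)H(z,x)$ with unimodular factors. Restrict these factors to $|x|,|y|,|z|\le CR$. The form is then $\gtrsim R^{3n-n/2}$, while the product of the norms is $O(R^{2n})$. Hence the operator norm is $\gtrsim R^{n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
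We use the Cauchy integral method of \cite{CRW}. By linearity and symmetry we may take $\vec b=(b,0)$, with $b$ real and $\|b\|_{BMO}=1$. Suppose first that $b$ is bounded. Then
\[
T_{m;\vec b}(f_1,f_2)=\frac1{2\pi i}\int_{|z|=\epsilon}e^{zb}\,T_m(e^{-zb}f_1,f_2)\,\frac{dz}{z^2}.
\]
Choose $r_j^*<r_j$ that still satisfy (\ref{eq:range}), and let $\lambda=\mathrm{Re}\,z$. We claim that for small $\epsilon$ the pair $(w_1e^{p_1\lambda b},w_2)$ belongs to $A_{\vec P,\vec r^{\,*}}$, uniformly in $z$.

The $j$th factor in (\ref{eq:w}) is the average $\langle w_j^{-1/p_j}\rangle_{q_j,Q}$, where $1/q_j=1/r_j-1/p_j$. The change of weights multiplies $w_1^{-1/p_1}$ by $e^{-\lambda b}$ and $w_0^{-1/p_0}$ by $e^{\lambda b}$. The product is therefore unchanged if $b$ is replaced by $b$ minus its mean on $Q$. Passing from $r_j$ to $r_j^*$ strictly decreases $q_j$. The claim now follows from the inequalities of H\"older and of John--Nirenberg.

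Applying (\ref{eq:weighted}) under the integral gives the theorem for bounded $b$. For general $b$, truncate $b$ and use Theorem~\ref{thm:hor} and Fatou's lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} L. Becker and P. Durcik, \emph{The shifted bilinear Hilbert transform}, arXiv:2603.20173.

\bibitem{BDL} L. Becker, P. Durcik and F. Y.-H. Lin, \emph{On trilinear singular Brascamp--Lieb integrals}, preprint, 2024.

\bibitem{CHL} J. Chen, M. Hsu and F. Y.-H. Lin, \emph{A sharp H\"ormander condition for bilinear Fourier multipliers with Lipschitz singularities}, arXiv:2403.04721.

\bibitem{CM} R. R. Coifman and Y. Meyer, \emph{Au del\`a des op\'erateurs pseudo-diff\'erentiels}, Ast\'erisque 57 (1978).

\bibitem{CRW} R. R. Coifman, R. Rochberg and G. Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. 103 (1976).

\bibitem{CDO} A. Culiuc, F. Di Plinio and Y. Ou, \emph{Domination of multilinear singular integrals by positive sparse forms}, J. London Math. Soc. 98 (2018).

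\bibitem{DT} C. Demeter and C. Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. 132 (2010).

\bibitem{H} L. H\"ormander, \emph{Estimates for translation invariant operators in $L^p$ spaces}, Acta Math. 104 (1960).

\bibitem{Ko} V. Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. 28 (2012).

\bibitem{KTZ} V. Kova\v c, C. Thiele and P. Zorin-Kranich, \emph{Dyadic triangular Hilbert transform of two general functions and one not too general function}, Forum Math. Sigma 3 (2015).

\bibitem{LT} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. 146 (1997).

\bibitem{LOPTG} A. K. Lerner, S. Ombrosi, C. P\'erez, R. H. Torres and R. Trujillo-Gonz\'alez, \emph{New maximal functions and multiple weights for the multilinear Calder\'on--Zygmund theory}, Adv. Math. 220 (2009).

\bibitem{LMO} K. Li, J. M. Martell and S. Ombrosi, \emph{Extrapolation for multilinear Muckenhoupt classes and applications}, Adv. Math. 373 (2020).

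\bibitem{LS} K. Li and W. Sun, \emph{Weighted estimates for multilinear Fourier multipliers}, arXiv preprint, 2012.

\bibitem{LLWW} W. Li, B. Liu, H. Wang and S. Wu, \emph{The triangular Hilbert transform: the full H\"older range and maximal truncations}, arXiv:2612.22040.

\bibitem{NS} A. Nagel and E. M. Stein, \emph{On certain maximal functions and approach regions}, Adv. Math. 54 (1984).

\bibitem{OA} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint, 2026, github.com/openai/math.

\bibitem{Th} C. Thiele, \emph{Wave Packet Analysis}, CBMS Regional Conference Series in Mathematics 105, Amer. Math. Soc., 2006.

\bibitem{To} N. Tomita, \emph{A H\"ormander type multiplier theorem for multilinear operators}, J. Funct. Anal. 259 (2010).

\end{thebibliography}

\end{document}
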